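\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\rg}{\mathrm{rg}\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{On blowup for timelike minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth self-similar timelike minimal graphs in $4$ space dimensions and codimension $5$. Their curvature blows up at a point while they remain uniformly timelike and of bounded slope. We prove that this blowup is stable up to finitely many directions, without symmetry assumptions. This disproves Majda's conjecture that smooth solutions of totally linearly degenerate systems can break down only by leaving the state space.
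\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent We study the quasilinear wave equation
\begin{equation}
\label{eq:main}
g^{\mu\nu}\partial_\mu\partial_\nu u=0,\qquad g_{\mu\nu}=\eta_{\mu\nu}+\partial_\mu u\cdot\partial_\nu u,
\end{equation}
for $u=u(t,x)\in\R^5$ and $x\in\R^4$. Here $\eta=\mathrm{diag}(-1,1,1,1,1)$ and $(g^{\mu\nu})$ is the inverse of $(g_{\mu\nu})$. Eq.~\eqref{eq:main} says that the graph of $u$ is a minimal submanifold of the Minkowski space $\R^{1+9}$. It is the Euler--Lagrange equation of the volume $\int\sqrt{-\det g}$, and it is invariant under the scaling
\[ u(t,x)\mapsto \lambda u(t/\lambda,x/\lambda),\qquad\lambda>0. \]
This scaling preserves the size of $\partial u$. A self-similar solution may therefore become singular although its first derivatives stay bounded.

\subsection{Basic well-posedness theory}
We regard $V=(V_0,\dots,V_4)$, $V_\mu=\partial_\mu u$, as the unknown and work in the state space
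\[ \mc O:=\{V\in(\R^5)^5: |V_0|<1\}, \]
on which $g_{\mu\nu}(V)=\eta_{\mu\nu}+V_\mu\cdot V_\nu$ is Lorentzian. There are two standard first-order forms of Eq.~\eqref{eq:main}. One is the symmetric system
\begin{equation}
\label{eq:sym}
-g^{00}\partial_tV_0-2g^{0i}\partial_iV_0-g^{ij}\partial_iV_j=0,\qquad g^{ij}\partial_tV_j-g^{ij}\partial_jV_0=0,
\end{equation}
and the other is the system of conservation laws
\begin{equation}
\label{eq:cons}
\partial_\mu P^\mu(V)=0,\qquad \partial_tV_i-\partial_iV_0=0,\qquad P^\mu:=\sqrt{-\det g}\,g^{\mu\nu}V_\nu .
\end{equation}
The Cauchy problem is locally well-posed for $(u,\partial_tu)\in H^k\times H^{k-1}(\R^4)$, $k\geq5$, provided $V$ takes values in a compact subset of $\mc O$. If the lifespan is finite, then one of two things happens \cite[Chapter 2]{Maj84}:
\begin{itemize}
\item[(A)] $V$ leaves every compact subset of $\mc O$;
\item[(B)] $V$ stays in a compact subset of $\mc O$, and $\partial V$ is unbounded.
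\end{itemize}

\subsection{Linear degeneracy}
The familiar cause of (B) is the steepening of plane waves. A hyperbolic system is \emph{totally linearly degenerate} if, in every direction, each characteristic speed has vanishing derivative along its own eigenvectors. For such a system simple plane waves do not steepen.

\begin{proposition}
\label{prop:LD}
On $\mc O$, the system \eqref{eq:sym} is symmetric hyperbolic, and the system \eqref{eq:cons} is hyperbolic with speeds of constant multiplicity. Both are totally linearly degenerate. For $V=\partial u$, each of them is equivalent to Eq.~\eqref{eq:main}.
\end{proposition}

Majda \cite[p.~89]{Maj84} conjectured that smooth solutions of totally linearly degenerate systems are typically global unless (A) occurs, and in particular that (B) does not occur for any smooth data. The minimal surface equation and its relatives, the Chaplygin gas and Born--Infeld theory, are the standard examples of such systems.

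\subsection{The main result}
We show that (B) does occur. The singularity is placed at the origin of spacetime, and we set
\[ \mc M:=\{(t,x)\in\R\times\R^4: t\leq0\}\setminus\{(0,0)\}. \]

\begin{theorem}
\label{thm:profile}
There exists a sequence of distinct solutions $u_n\in C^\infty(\mc M,\R^5)$ of Eq.~\eqref{eq:main} which are homogeneous of degree one and satisfy
\[ |\partial_tu_n|\leq\tfrac23,\qquad |\nabla u_n|\lesssim1,\qquad \|\nabla^2u_n(t,\cdot)\|_{L^\infty(\B_{|t|})}=c_n|t|^{-1} \]
with $c_n>0$.
\end{theorem}

The next theorem produces this blowup from localized data without any symmetry. We write $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\mc H^k(\Omega):=H^k\times H^{k-1}(\Omega,\R^5)$.

\begin{theorem}
\label{thm:main}
Let $u_*=u_n$ with $n$ sufficiently large, and let $k$ be a sufficiently large integer. There exist $\delta,\omega>0$, pairs of functions $\mb u_0,\mb e_1,\dots,\mb e_N$ in $C_c^\infty(\R^4,\R^5)^2$, and a Lipschitz map
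\[ a:\{\mb f\in\mc H^k(\R^4):\|\mb f\|_{\mc H^k(\R^4)}\leq\delta\}\to\R^N,\qquad a(\mb 0)=0, \]
with the following property. The solution $u$ of Eq.~\eqref{eq:main} with data
\[ u[-1]=\mb u_0+\mb f+\sum_{i=1}^Na_i(\mb f)\mb e_i \]
exists on $[-1,0)\times\R^4$, extends as a $C^2$ function to $\{t=0,\ x\neq0\}$, and satisfies
\[ |\partial_tu|\leq\tfrac45,\qquad |\nabla u|\lesssim1,\qquad \|\nabla^2u(t,\cdot)\|_{L^\infty(\R^4)}\simeq|t|^{-1}. \]
Moreover, for all $t\in[-1,0)$, the difference $v=u-u_*$ obeys
\begin{equation}
\label{eq:conv}
\big\|\big(|t|^{-1}v(t,|t|\,\cdot),\partial_tv(t,|t|\,\cdot)\big)\big\|_{\mc H^k(\B_4)}\lesssim|t|^\omega\|\mb f\|_{\mc H^k(\R^4)}.
\end{equation}
\end{theorem}

The choice $\mb f=\mb 0$, or any small smooth compactly supported $\mb f$, gives the following.

\begin{corollary}
\label{cor:majda}
The totally linearly degenerate systems \eqref{eq:sym} and \eqref{eq:cons} have solutions with data in $C_c^\infty(\R^4)$ which stay in a compact subset of $\mc O$ and whose gradient blows up in finite time.
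\end{corollary}

We add a few comments.
\begin{itemize}
\item The singularity is geometric. On $|x|=|t|$ the solution $u_*$ is close to a static, nonflat minimal cone. By the Gauss equation and Eq.~\eqref{eq:conv}, the scalar curvature of the graph of $u$ is of size $t^{-2}$ there as $t\to0$.

\item If $\mb f$ is restricted to a closed complement of the span of the $\mb e_i$, the data in Theorem \ref{thm:main} form a Lipschitz manifold of finite codimension. We do not compute $N$, and we do not obtain an open set of data. Thus we disprove the assertion that (B) never occurs. The weaker statement that (B) is not generic remains open.

\item The systems \eqref{eq:sym} and \eqref{eq:cons} agree under the constraint $\partial_iV_j=\partial_jV_i$, which is propagated. We do not claim that \eqref{eq:cons} has a Friedrichs symmetrizer in the absence of this constraint.

\item The construction needs codimension greater than one. It does not decide whether (B) occurs for scalar $u$.
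\end{itemize}

\subsection{Related work}
Small solutions of the timelike minimal surface equation are global, see Brendle \cite{Bre02}, Lindblad \cite{Lin04}, and, in higher codimension, Allen, Andersson and Isenberg \cite{AAI06}. The hyperbolic structure of such equations is analyzed in \cite{Bre04, Dua17}. Global existence results for the Chaplygin gas that support Majda's conjecture include \cite{God07, HouYin19}.

For large data, singularities are known at which the induced metric degenerates \cite{EggHop09, NguTia13}; see also \cite{Won18} for breakdown in axial symmetry. The result closest to ours is due to Bahouri, Marachli and Perelman \cite{BMP21}. They construct hypersurfaces in $\R^{1+8}$ that blow up by concentrating a static solution asymptotic to the Simons cone. These solutions are symmetric and of finite regularity, and they are not graphs of bounded slope, so they do not realize (B). We are not aware of an earlier example of (B) for timelike minimal graphs in any dimension or codimension.

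The static cone behind our solutions is of the type discovered by Lawson and Osserman \cite{LawOss77}. Smooth minimal graphs asymptotic to such cones were found by Ding and Yuan \cite{DinYua06}. The particular cone that we use, and the fact that static solutions spiral around it, are due to Xu, Yang and Zhang \cite{XYZ19}. The passage from such a spiral to countably many self-similar solutions is a well-known device for semilinear equations, cf.~\cite{Biz00, CRS19}.

Our stability proof is based on the idea of Donninger and Sch\"orkhuber \cite{DonSch16}, who treated ODE blowup for the focusing wave equation without symmetry. In similarity coordinates the blowup solution is static, and an adapted higher energy makes the evolution in a cone contractive up to compact terms. The finitely many remaining directions are removed by a Lyapunov--Perron argument. Later developments include \cite{MRRS22, Ost24, DonMos26}. In these works the principal part of the original equation has constant coefficients. Here it is the wave operator of a curved metric that depends on the solution.

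\subsection{Outline of the proof}
\begin{itemize}
\item An equivariant ansatz reduces self-similar solutions to an ODE which is singular at the center and at the lightcone. The solutions that are smooth at the center spiral around the static cone. Those that are smooth at the lightcone form an analytic curve through it. The two families meet infinitely often.

\item Commuting the linearized equation with $j$ coordinate derivatives produces errors proportional to $j$, which compete with the gain from scaling. We therefore construct a timelike vector field $Z$ which decreases the rescaled frequency of every light ray, and commute only with $Z$. The construction of $Z$ uses a monotonicity property of the profile and H\"ormander's convexification \cite[Chapter XXVIII]{Hor85}. The commutation is related to the redshift method \cite{DafRod09, War15} and to the nontrapping estimates in \cite{Vas13}.

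\item The nonlinearity loses a derivative, so Duhamel's formula is not available at top order. We replace the semigroup by the map that evolves for a fixed similarity time. This map satisfies a two-norm inequality of the kind used for transfer operators \cite{Hen93}, which is enough for a discrete Lyapunov--Perron argument.
\end{itemize}

\subsection{Notation}
Greek indices run from $0$ to $4$, Latin tensor indices from $1$ to $4$, and repeated indices are summed. We write $\nabla$ for spatial derivatives and $\partial$ for spacetime derivatives. The open ball of radius $R$ about $0\in\R^4$ is $\B_R$. We abbreviate $\mc H^j:=\mc H^j(\B_4)$ and denote its norm by $\|\cdot\|_j$. Subscripts on a constant $C$ indicate its dependence on the parameters $j$ and $L$ of Section \ref{sec:lin}.

\section{Preliminary transformations}

\subsection{First-order forms}
\begin{proof}[Proof of Proposition \ref{prop:LD}]
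On $\mc O$ we have $g_{00}<0$ and $(g_{ij})>0$. Hence $g^{00}<0$ and $(g^{ij})>0$, so \eqref{eq:sym} is symmetric hyperbolic.

Fix a covector $\zeta$ and $b\in\R^5$, and raise indices with $g$. Under the variation $\delta V_\mu=\zeta_\mu b$ we have
\begin{equation}
\label{eq:var}
\delta g^{\mu\nu}=-\zeta^\mu V^\nu\cdot b-\zeta^\nu V^\mu\cdot b,\qquad
\delta\sqrt{-\det g}=\sqrt{-\det g}\;\zeta_\mu V^\mu\cdot b.
\end{equation}
It follows that
\begin{equation}
\label{eq:symbol}
\zeta_\mu\zeta_\nu\frac{\partial P^\mu}{\partial V_\nu}=\sqrt{-\det g}\;g^{\mu\nu}\zeta_\mu\zeta_\nu\,\Pi,\qquad \Pi:=I-g^{\alpha\beta}V_\alpha V_\beta^T .
\end{equation}
The symmetric matrix $\Pi$ is the inverse of $I+\eta^{\alpha\beta}V_\alpha V_\beta^T$. As $\mc O$ is connected and $\Pi=I$ at $V=0$, it is positive definite. By Eq.~\eqref{eq:symbol},
\[ \partial_\mu P^\mu(\partial u)=\sqrt{-\det g}\;\Pi\, g^{\mu\nu}\partial_\mu\partial_\nu u, \]
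which gives the equivalence with Eq.~\eqref{eq:main}. Also, $\partial P^0/\partial V_0$ is negative definite, so $(P^0,V_1,\dots,V_4)$ are coordinates on $\mc O$.

Let $\nu\in\S^3$, let $R$ be an eigenvector with speed $c$ in the direction $\nu$, and put $\zeta=(-c,\nu)$. In both systems $\zeta_0R_i=\zeta_iR_0$. If $c\neq0$, then $R_\mu=\zeta_\mu b$, and the first equation becomes $g^{\mu\nu}\zeta_\mu\zeta_\nu=0$. This has two simple roots $c_-<0<c_+$, each with a $5$-dimensional eigenspace. If $c=0$, then $R_0=0$ and the first equation imposes five conditions on $(R_i)$. They are independent, since $R_i=\nu_ib$ satisfies them only for $b=0$. Hence this eigenspace has dimension $15$, and the eigenspaces span $\R^{25}$.

The speed $0$ is constant. For $c_\pm$, Eq.~\eqref{eq:var} shows that $\delta g^{\mu\nu}\zeta_\mu\zeta_\nu=0$ along the eigenvectors. Since the roots are simple, $\delta c_\pm=0$.
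\end{proof}

\subsection{The equivariant ansatz}
Identify $\R^4$ with $\C^2$, and $\R^5$ with the tracefree symmetric $3\times3$ matrices, equipped with the Frobenius norm. Let
\[ H(x)=(2z_1\overline{z_2},|z_1|^2-|z_2|^2)\in\R^3,\qquad Q(x)=\sqrt{\tfrac32}\big(H(x)H(x)^T-\tfrac13|x|^4I\big), \]
for $x=(z_1,z_2)$. Then $Q$ is a homogeneous polynomial of degree $4$, and $Y:=Q|_{\S^3}$ maps $\S^3$ to $\S^4$. It is the composition of the Hopf map, with singular values $0,2,2$, and the Veronese map, which stretches lengths by $\sqrt3$. So $dY$ has singular values $0,\sqrt{12},\sqrt{12}$. For
\begin{equation}
\label{eq:ansatz}
u(t,x)=f(t,r)Y(x/r),\qquad r=|x|,
\end{equation}
the volume density with respect to $dt\,dr$ and the measure of $\S^3$ is
\[ r(r^2+12f^2)\sqrt{1+f_r^2-f_t^2}. \]

The map \eqref{eq:ansatz} is equivariant under $U(2)$, which acts on $\R^5$ through $SO(3)$. The stabilizer of $x\neq0$ acts by the rotations about $H(x)$, and the only vectors of $\R^5$ that it fixes are the multiples of $Q(x)$. Hence $\partial_\mu P^\mu(\partial u)$ is a radial multiple of $Y$. It vanishes precisely if the volume is stationary under variations of $f$, that is, if
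\begin{equation}
\label{eq:red}
\frac{(1-f_t^2)f_{rr}+2f_tf_rf_{tr}-(1+f_r^2)f_{tt}}{1+f_r^2-f_t^2}+\frac1rK\Big(\frac fr,f_r\Big)=0,
\end{equation}
where
\[ K(\varphi,p):=\frac{(3+12\varphi^2)p-24\varphi}{1+12\varphi^2}. \]
Eq.~\eqref{eq:red} has the static solution $f=\kappa r$ with $\kappa^2=\frac74$, $\kappa>0$. We call it \emph{the cone}.

\subsection{Self-similar solutions}
For $t<0$ put $f(t,r)=|t|U(\rho)$ with $\rho=r/|t|$. Then $f_r=U'$ and $f_t=\rho U'-U$, and Eq.~\eqref{eq:red} becomes
\begin{equation}
\label{eq:ode}
(1-\rho^2-U^2)U''+\big[1+U'^2-(\rho U'-U)^2\big]\frac{K(U/\rho,U')}{\rho}=0.
\end{equation}
With $\varphi=U/\rho$, $p=U'$ and a dot for $\rho\,\partial_\rho$, this is the system
\begin{equation}
\label{eq:sys}
\dot\varphi=p-\varphi,\qquad
\dot p=-\frac{1+p^2-\rho^2(p-\varphi)^2}{1-\rho^2(1+\varphi^2)}\,K(\varphi,p).
\end{equation}
The cone corresponds to the constant solution $(\kappa,\kappa)$.

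\section{Construction of the profiles}

\subsection{Solutions that are smooth at the center}
For $\rho\leq\frac13$ and $(\varphi,p)\in[0,2]^2$, the numerator and the denominator in Eq.~\eqref{eq:sys} are at least $\frac49$. We have $K(\varphi,0)\leq0$, and $K(\varphi,2)\geq0$ because $3+12\varphi^2\geq12\varphi$. Thus the vector field does not point outward on any side of the square. Consequently,
\begin{equation}
\label{eq:square}
[0,2]^2\text{ is forward invariant under Eq.~\eqref{eq:sys} while }\rho\leq\tfrac13.
\end{equation}
The same holds for the \emph{static system}, obtained by setting $\rho=0$ on the right-hand side of Eq.~\eqref{eq:sys}.

\begin{lemma}
\label{lem:center}
There exist $\varphi_0>0$ and a function $m$, analytic near $0\in\R^2$, with the following property. For small $\epsilon>0$, the solution $(\varphi_\epsilon,p_\epsilon)$ of Eq.~\eqref{eq:sys} with value $(\varphi_0,\varphi_0m(\varphi_0^2,\epsilon^2))$ at $\rho=\epsilon$ exists on $(0,\frac13]$ and takes values in $[0,2]^2$. Moreover, $\rho\varphi_\epsilon(\rho)=\rho^4\chi_\epsilon(\rho^2)$, where $\chi_\epsilon$ is analytic near $0$ and $\chi_\epsilon(0)>0$.
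\end{lemma}

\begin{proof}
Adjoin $y=\rho^2$, with $\dot y=2y$, to make the system autonomous. At the origin the linearization is
\[ \dot\varphi=p-\varphi,\qquad\dot p=24\varphi-3p,\qquad\dot y=2y, \]
with eigenvalues $3,-7,2$. The unstable manifold is analytic and tangent to $\{p=4\varphi\}$. By the symmetry $(\varphi,p)\mapsto(-\varphi,-p)$ it has the form $p=\varphi\,m(\varphi^2,y)$ with $m(0,0)=4$.

Choose $\varphi_0\leq\frac25$ and $y_0$ so small that $3\leq m\leq5$ for $|\varphi|\leq\varphi_0$, $|y|\leq y_0$. On the manifold, $\dot\varphi=(m-1)\varphi$. So for $\rho\leq\epsilon$ the solution stays in the square, and $\varphi=O(\rho^2)$. Eq.~\eqref{eq:square} takes care of $\epsilon\leq\rho\leq\frac13$.

The function $\chi=\varphi/\rho^3$ satisfies $\dot\chi=(m-4)\chi$ with $m-4=O(\rho^2)$. Hence it has a positive limit at $\rho=0$. In the variable $y$,
\[ \frac{d\chi}{dy}=\chi\,\frac{m(y^3\chi^2,y)-4}{2y}. \]
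The right-hand side is analytic in $(y,\chi)$ across $y=0$, and therefore $\chi$ is analytic at $y=0$.
\end{proof}

\begin{lemma}
\label{lem:spiral}
There exist $\rho_1\in(0,\frac14]$ and a real-linear isomorphism $z:\R^2\to\C$ such that
\[ z_\epsilon:=z(\varphi_\epsilon(\rho_1)-\kappa,\,p_\epsilon(\rho_1)-\kappa) \]
is a continuous curve in $\C\setminus\{0\}$ for small $\epsilon>0$. As $\epsilon\to0$, we have $z_\epsilon\to0$, and a continuous argument of $z_\epsilon$ tends to $+\infty$.
\end{lemma}

\begin{proof}
We first consider the solution of the static system through the point $(\varphi_0,\varphi_0m(\varphi_0^2,0))$. It stays in $[0,2]^2$ and tends to $(0,0)$ in the past. Set
\[ \Lambda:=\frac{(1+12\varphi^2)(1+\varphi p)}{(1+\varphi^2)^2\sqrt{1+p^2}}. \]
Along the static system,
\begin{align*}
\frac{\dot\Lambda}{\Lambda}&=\frac{p-\varphi}{1+\varphi p}\Big[K+\frac{24\varphi(1+\varphi p)}{1+12\varphi^2}+p-\frac{4\varphi(1+\varphi p)}{1+\varphi^2}\Big]\\
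&=\frac{4(p-\varphi)^2}{(1+\varphi p)(1+\varphi^2)},
\end{align*}
since the first two terms in the bracket add up to $3p$. By LaSalle's principle, the forward limit set consists of equilibria. The only equilibria in the square are $(0,0)$ and $(\kappa,\kappa)$. The first is excluded, because $\Lambda(0,0)=1$ and $\Lambda>1$ along our solution. So the solution converges to $(\kappa,\kappa)$.

The linearization of the static system at $(\kappa,\kappa)$ is
\[ \begin{pmatrix}-1&1\\-\frac94&-3\end{pmatrix},\qquad\text{with eigenvalues }-2\pm\tfrac{\sqrt5}{2}\mathrm i. \]
Since $(\kappa,\kappa)$ solves Eq.~\eqref{eq:sys} for all $\rho$, a suitable linear coordinate $z$ centered there satisfies
\[ \big|\dot z-(-2+\tfrac{\sqrt5}{2}\mathrm i)z\big|\leq C(|z|+\rho^2)|z|. \]
Choose $\delta_1>0$ and $\rho_1\leq\frac14$ with $C(\delta_1+\rho_1^2)\leq\frac12$. For $0<|z|\leq\delta_1$ and $\rho\leq\rho_1$ we then have
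\begin{equation}
\label{eq:rot}
(\log|z|)^\cdot\leq-1,\qquad(\arg z)^\cdot\geq\tfrac12.
\end{equation}

In the time $\sigma=\log(\rho/\epsilon)$, the solution $(\varphi_\epsilon,p_\epsilon)$ depends continuously on $\epsilon\geq0$, and for $\epsilon=0$ it is the static solution above. Fix $\sigma_1$ at which the latter satisfies $0<|z|<\delta_1$. The same is true for small $\epsilon$, with an argument that is continuous up to $\epsilon=0$. Now integrate Eq.~\eqref{eq:rot} from $\sigma_1$ to $\log(\rho_1/\epsilon)$.
\end{proof}

\subsection{Solutions that are smooth at the lightcone}
Eq.~\eqref{eq:ode} is singular on the circle $\rho^2+U^2=1$. The cone crosses this circle at $(\cos\vartheta_*,\sin\vartheta_*)$, where $\tan\vartheta_*=\kappa$.

\begin{lemma}
\label{lem:outer}
For $\vartheta$ near $\vartheta_*$ there exist solutions $f_\vartheta$ of Eq.~\eqref{eq:red} on $\{t\leq0,\ r>0,\ r\geq\rho_1|t|\}$ which are homogeneous of degree one and analytic in $(t,r,\vartheta)$. They are pairwise distinct, and $f_{\vartheta_*}=\kappa r$.
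\end{lemma}

\begin{proof}
Put $\rho=\cos\vartheta+y$ and $U=\sin\vartheta+yq$. With primes for $\partial_y$, Eq.~\eqref{eq:ode} becomes
\[ yq'=p-q,\qquad yp'=\frac{[1+p^2-(\rho p-U)^2]\,K(U/\rho,p)}{\rho\,(2\cos\vartheta+2q\sin\vartheta+y+yq^2)}. \]
Let $p_\vartheta$ be the solution of $K(\tan\vartheta,p)=0$. The right-hand sides vanish at $y=0$, $q=p=p_\vartheta$. Their Jacobian $J$ in $(q,p)$ at this point is triangular. For $\vartheta=\vartheta_*$ its eigenvalues are
\[ -1\qquad\text{and}\qquad\frac{(1+\kappa^2)\,\partial_pK(\kappa,\kappa)}{2}=\frac{11}{4}\cdot\frac{12}{11}\cdot\frac12=\frac32 . \]
Neither is a positive integer. By the Briot--Bouquet theorem, there is a solution with $q(0)=p(0)=p_\vartheta$ which is analytic in $(y,\vartheta)$ near $(0,\vartheta_*)$, and it is unique among analytic solutions. Indeed, after rescaling $y$, this is the implicit function theorem for absolutely convergent power series, since $l-J$ is invertible for all integers $l\geq1$. For $\vartheta=\vartheta_*$ the solution is the cone. Different $\vartheta$ give different solutions, since they cross the circle at different points.

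Away from the circle, Eq.~\eqref{eq:ode} is regular along the cone. So the solutions extend to $\rho\in[\rho_1,1]$ if $\vartheta$ is close to $\vartheta_*$. For $\rho\geq1$ we write $f=rF(t/r)$. Then the numerator in Eq.~\eqref{eq:red} equals $r^{-1}(t^2/r^2-1-F^2)F''$. The resulting ODE is regular on $t/r\in[-1,0]$ along $F\equiv\kappa$, and analytic dependence on the data finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}
Let $\tilde z(\vartheta)\in\C$ be the coordinate $z$ of the solution $f_\vartheta$ at $\rho=\rho_1$. This function is analytic and vanishes at $\vartheta_*$. It is not constant, since $f_\vartheta$ is determined by its Cauchy data at $\rho_1$. Hence
\[ \tilde z(\vartheta)=(\vartheta-\vartheta_*)^l(c+O(\vartheta-\vartheta_*)) \]
with $l\geq1$ and $c\neq0$. A short arc $\vartheta\geq\vartheta_*$ of this curve can therefore be written as $\{se^{\mathrm i\beta(s)}:0\leq s\leq s_0\}$ with $\beta$ continuous.

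By Lemma \ref{lem:spiral}, $\arg z_\epsilon-\beta(|z_\epsilon|)$ is continuous and tends to $+\infty$ as $\epsilon\to0$. It is a multiple of $2\pi$ along a sequence $\epsilon_n\to0$. Thus $z_{\epsilon_n}=\tilde z(\vartheta_n)$ with $\vartheta_n\downarrow\vartheta_*$ strictly, after passing to a subsequence. The two solutions match at $\rho_1$ and define a solution $u_n$ of the form \eqref{eq:ansatz}.

Near the axis, $u_n=|t|^{-3}\chi_{\epsilon_n}(|x|^2/t^2)Q(x)$. So $u_n$ is smooth on $\mc M$, and $c_n>0$. Its profile $U_n$ satisfies
\begin{equation}
\label{eq:mono}
0\leq U_n(\rho)\leq2\rho,\qquad0\leq U_n'(\rho)\leq2\qquad\text{for }\rho\in[0,\tfrac13].
\end{equation}
In particular, $|\partial_tu_n|=\rho|p-\varphi|\leq\frac23$ there, and $\nabla u_n$ is bounded. Finally, by Lemma \ref{lem:outer},
\begin{equation}
\label{eq:tocone}
u_n\to\kappa rY\quad\text{in }C^\infty_{\mathrm{loc}}\big(\mc M\cap\{|x|\geq|t|/4\}\big).
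\end{equation}
By homogeneity, the bounds hold on all of $\mc M$ once finitely many $n$ are discarded. \qed

\section{The linear evolution}
\label{sec:lin}

\noindent From now on $u_*=u_n$ with $n$ large, $U=U_n$, and $g$ is the metric induced by $u_*$. Its components are homogeneous of degree $0$. The linearization of Eq.~\eqref{eq:main} at $u_*$ has the form
\begin{equation}
\label{eq:lin}
g^{\mu\nu}\partial_\mu\partial_\nu v+B^\mu\partial_\mu v=0,
\end{equation}
where the matrices $B^\mu$ are smooth on $\mc M$ and homogeneous of degree $-1$.

\subsection{Function spaces}
Let $L\geq4$ and $\lambda=e^{-L}$. We work in the region
\[ \mc D:=\Big\{(t,x):-1\leq t\leq\min\big\{0,\ 1-\tfrac{|x|}2,\ \tfrac{|x|-\lambda}{2}\big\}\Big\}. \]
It is a compact subset of $\mc M$ with base $\{-1\}\times\overline{\B_4}$, and it contains all points with $-1\leq t\leq-\lambda$ and $|x|\leq4|t|$. Since $g\geq\eta$ as quadratic forms, the hypersurfaces $t=\gamma(x)$ with $\mathrm{Lip}\,\gamma\leq\frac12$ are uniformly spacelike. We set
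\[ \tn{v}_j:=\sup_\gamma\sum_{|\alpha|\leq j}\|\partial^\alpha v\|_{L^2(\mc D\cap\{t=\gamma(x)\})}, \]
where the supremum runs over these hypersurfaces. We also define the rescaled data
\[ \mb Tv:=\big(\lambda^{-1}v(-\lambda,\lambda\,\cdot),\ \partial_tv(-\lambda,\lambda\,\cdot)\big)\big|_{\B_4}. \]
Note that $\mb Tu_*=u_*[-1]$.

In view of the nonlinear problem, we consider all equations
\begin{equation}
\label{eq:pert}
\tilde g^{\mu\nu}\partial_\mu\partial_\nu v+\tilde B^\mu\partial_\mu v=E
\end{equation}
on $\mc D$ whose coefficients are smooth and satisfy
\begin{equation}
\label{eq:close}
\tn{\tilde g^{\mu\nu}-g^{\mu\nu}}_{j-1}+\tn{\tilde B^\mu-B^\mu}_{j-1}\leq\epsilon .
\end{equation}

\begin{lemma}
\label{lem:energy}
Let $j\geq5$ and let $\epsilon$ be small, depending on $j$ and $L$. Then smooth solutions of Eq.~\eqref{eq:pert} satisfy
\[ \tn v_j\leq C_{j,L}\big(\|v[-1]\|_j+\tn E_{j-1}\big). \]
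If $E=0$, then $\sum_{|\alpha|\leq j}\|\partial^\alpha v(-1,\cdot)\|_{L^2(\B_4)}\leq C_j\|v[-1]\|_j$.
\end{lemma}

\begin{proof}
This is the usual energy estimate, cf.~\cite[Chapter VI]{Hor97}. Higher time derivatives at $t=-1$ are computed from the equation. For $|\alpha|\leq j-1$, apply $\partial^\alpha$ and multiply by $\partial_t\partial^\alpha v$. The vector field $\partial_t$ is timelike, so the flux through each admissible hypersurface is coercive. Since $j-1>3$, the Sobolev product estimates on time slices control the commutators. Gronwall's inequality gives the claim.
\end{proof}

\subsection{A redshift vector field}
Let $\D$ be the Levi-Civita connection of $g$. For a function $\Theta$, we write $\D\Theta$ for its gradient and $\D^2\Theta$ for its Hessian.

\begin{lemma}
\label{lem:convex}
There exists a smooth function $\Theta$ on $\{t<0,\ |x|\leq4|t|\}$, homogeneous of degree $2$, such that $Z:=\D\Theta$ is future-directed timelike and $\D^2\Theta(\ell,\ell)>0$ for all null vectors $\ell\neq0$.
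\end{lemma}

\begin{proof}
Let $A:=t^2/2$. Its gradient $t\,\D t$ is future-directed timelike, and
\[ \D^2A(\ell,\ell)=dt(\ell)^2+t\,\D^2t(\ell,\ell). \]
For the cone the metric is a product, so that $\D^2t=0$. By Eq.~\eqref{eq:tocone} and compactness, $\D^2A$ is therefore positive on null vectors for $\frac14\leq\rho\leq4$, provided $n$ is large.

We now work in $\rho\leq\frac13$. Let $X=(t,x,u_*)\in\R^{1+9}$ be the position vector, and let
\[ s^2:=-\langle X,X\rangle=t^2(1-\rho^2-U^2),\qquad\phi:=\frac A{s^2}=\frac1{2(1-\rho^2-U^2)}. \]
By Eq.~\eqref{eq:mono}, $s^2>0$, and $\phi'(\rho)>0$ for $\rho>0$. By homogeneity, $X$ is tangent to the graph and corresponds to $S=t\partial_t+x^i\partial_i$. Hence $\D(s^2)=-2S$ is future-directed timelike, and $\D^2(s^2)=-2g$ vanishes on null vectors.

We claim that $\D^2A(\ell,\ell)>0$ if $\ell\neq0$ is null and $d\phi(\ell)=0$. On the axis we have $\partial u_*=0$, hence $\D^2t=0$, and the claim is clear. Off the axis we use coordinates $(s,\rho,\nu)$, $\nu\in\S^3$, in which $X=s\sqrt{2\phi}\,(-1,\rho\nu,UY(\nu))$. Then
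\[ g=-ds^2+s^2\big(b(\rho)\,d\rho^2+h_\rho\big),\qquad h_\rho=2\phi\,\big(\rho^2|d\nu|^2+U^2|dY|^2\big), \]
with $b>0$. The vector $\ell$ is the sum of a multiple of $\partial_s$ and a vector $e\neq0$ tangent to $\S^3$. From $A=s^2\phi$ we get
\[ \D^2A(\ell,\ell)=s^2\,\D^2\phi(\ell,\ell)=\frac{s^2\phi'}{2b}\,(\partial_\rho h_\rho)(e,e). \]
This is positive by Eq.~\eqref{eq:mono}, which proves the claim.

By compactness there is $M>0$ such that $\D^2A+Ms^2d\phi\otimes d\phi$ is positive on null vectors for $\rho\leq\frac14$. Fix $y_1\in(\phi(\frac14),\phi(\frac13))$ and a smooth $\chi\geq0$ with $\chi(y)=1$ for $y\leq\phi(\frac14)$ and $\chi(y)=0$ for $y\geq y_1$. Define $G$ by
\[ G'(y)=\exp\Big(-M\int_y^\infty\chi\Big),\qquad G(y_1)=y_1 . \]
Then $0<G'\leq1$, $G''=M\chi G'$ and $G(y)\geq y$, with $G(y)=y$ for $y\geq y_1$. Put $\Theta:=s^2G(\phi)$ for $\rho\leq\frac13$ and $\Theta:=A$ for $\rho\geq\frac13$. For $\rho\leq\frac13$,
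\[ \D\Theta=G'\,\D A+(G-\phi G')\,\D(s^2) \]
is future-directed timelike, because $G-\phi G'\geq0$. For null $\ell\neq0$,
\[ \D^2\Theta(\ell,\ell)=G'\big[\D^2A(\ell,\ell)+M\chi s^2d\phi(\ell)^2\big]>0. \qedhere \]
\end{proof}

\subsection{The top-order estimate}
The next result is the core of the stability proof.

\begin{proposition}
\label{prop:top}
There exists $j_0\geq6$ with the following property. Let $j\geq j_0$, let $L$ be large depending on $j$, and let $\epsilon$ be small depending on $j$ and $L$. Then every smooth solution of Eq.~\eqref{eq:pert} with $E=0$ and $v[-1]=\mb f$ satisfies
\[ \|\mb Tv\|_j\leq\tfrac18\|\mb f\|_j+C_{j,L}\|\mb f\|_{j-1}. \]
\end{proposition}

\begin{proof}
We introduce similarity coordinates and a rescaled unknown by
\[ \tau=-\log|t|,\qquad\xi=x/|t|,\qquad v(t,x)=|t|\psi(\tau,\xi). \]
In this proof, derivatives of $\psi$ and all integrals refer to $(\tau,\xi)$, which ranges over the cylinder $\mc Q=[0,L]\times\overline{\B_4}$. The equation takes the form
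\[ \tilde{\mc P}\psi+\tilde b^\mu\partial_\mu\psi+\tilde c\psi=0,\qquad\tilde{\mc P}=\tilde h^{\mu\nu}\partial_\mu\partial_\nu . \]
We omit the tildes for the coefficients that come from Eq.~\eqref{eq:lin}. These do not depend on $\tau$, and $h^{\mu\nu}$ is the inverse of the metric $t^{-2}g$. The components of $Z$ do not depend on $\tau$ either.

Let $\pi:=-\mc L_Zh$, where $\mc L$ is the Lie derivative. Then $[\mc P,Z]=\pi^{\mu\nu}\partial_\mu\partial_\nu$ up to first-order terms. Since $\mc L_Zg=2\D^2\Theta$, Lemma \ref{lem:convex} shows that $\pi(\zeta,\zeta)>0$ whenever $h(\zeta,\zeta)=0$ and $\zeta\neq0$. By Finsler's lemma \cite{Fin37}, this implies that at each point $\pi+\mu h$ is positive definite for some real $\mu$. The admissible $\mu$ form an open interval. A partition of unity therefore gives a smooth function $\mu(\xi)$ and $c_0>0$ with
\begin{equation}
\label{eq:finsler}
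\pi(\zeta,\zeta)+\mu\,h(\zeta,\zeta)\geq c_0|\zeta|^2\qquad\text{on }\mc Q.
\end{equation}

We write $\mc E$ for any quantity bounded by
\[ C_{j,L}\big(\epsilon\|\mb f\|_j+\|\mb f\|_{j-1}\big)\|\mb f\|_j . \]
Each face of $\partial\mc Q$ is one of the hypersurfaces in the definition of $\tn{\cdot}_j$. So by Lemma \ref{lem:energy} at levels $j$ and $j-1$, an integral over $\mc Q$ or $\partial\mc Q$ of $|\partial^\alpha\psi||\partial^\beta\psi|$ is of type $\mc E$ if $|\alpha|\leq j$ and $|\beta|\leq j-1$.

\smallskip
\emph{Step 1: Commutation.} Set $m=j-1$ and $w=Z^m\psi$. Applying $Z^m$ to the equation gives
\begin{equation}
\label{eq:comm}
\tilde{\mc P}w=m\,\pi^{\mu\nu}\partial_\mu\partial_\nu Z^{m-1}\psi-b^\mu\partial_\mu w+R .
\end{equation}
The remainder $R$ contains two kinds of terms. The first kind has smooth coefficients and at most $j-1$ derivatives of $\psi$. The second kind has at most $j$ derivatives of $\psi$, multiplied by at most $j-1$ derivatives of the differences in Eq.~\eqref{eq:close}. The product estimates give
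\[ \|R\|_{L^2(\mc Q)}\leq C_{j,L}(\epsilon\|\mb f\|_j+\|\mb f\|_{j-1}). \]

\emph{Step 2: The energy identity.} Consider the current
\[ J^\mu=e^{2\tau}\big(\tilde h^{\mu\nu}\partial_\nu w\cdot Zw-\tfrac12Z^\mu\tilde h^{\alpha\beta}\partial_\alpha w\cdot\partial_\beta w\big). \]
For small $\epsilon$ we have $\partial_\mu J^\mu=e^{2\tau}(\tilde{\mc P}w\cdot Zw+O(|\partial w|^2))$, with a constant independent of $j$ and $L$. The faces $\tau=L$ and $|\xi|=4$ are spacelike future boundaries, and $Z$ is future-directed timelike. So the outward flux of $J$ through them is nonpositive. With $I:=\int_{\mc Q}e^{2\tau}|\partial w|^2$, the divergence theorem and Eq.~\eqref{eq:comm} yield
\[ m\int_{\mc Q}e^{2\tau}\pi^{\mu\nu}\partial_\mu\partial_\nu Z^{m-1}\psi\cdot Zw\leq C_j\|\mb f\|_j^2+C_0I+\mc E, \]
where $C_0$ is independent of $j$ and $L$.

On the left we integrate by parts once in $Z$ and once in $\partial_\mu$. The boundary terms and the terms with differentiated coefficients are of type $\mc E$. Hence
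\[ \int_{\mc Q}e^{2\tau}\pi^{\mu\nu}\partial_\mu\partial_\nu Z^{m-1}\psi\cdot Zw=\int_{\mc Q}e^{2\tau}\pi^{\mu\nu}\partial_\mu w\cdot\partial_\nu w+\mc E. \]
Eq.~\eqref{eq:comm} also gives $\|\tilde{\mc P}w\|_{L^2(\mc Q)}\leq C_{j,L}\|\mb f\|_j$. Replacing $h$ by $\tilde h$ and integrating by parts, we find
\[ \int_{\mc Q}e^{2\tau}\mu(\xi)\,h^{\alpha\beta}\partial_\alpha w\cdot\partial_\beta w=-\int_{\mc Q}e^{2\tau}\mu(\xi)\,\tilde{\mc P}w\cdot w+\mc E=\mc E. \]
Together with Eq.~\eqref{eq:finsler}, this shows that $(mc_0-C_0)I\leq C_j\|\mb f\|_j^2+\mc E$. We fix $j_0\geq6$ with $(j_0-1)c_0\geq C_0+1$. For $\Omega=(L-4,L-1)\times\B_4$ we conclude that
\[ \|Z^j\psi\|_{L^2(\Omega)}^2\leq C_je^{-2L}\|\mb f\|_j^2+\mc E. \]

\emph{Step 3: The remaining derivatives.} Since $Z$ is timelike, the symbols $\zeta(Z)$ and $h(\zeta,\zeta)$ have no common zero $\zeta\neq0$. The interior elliptic estimate on $\Omega'=(L-3,L-2)\times\B_3$ reads
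\[ \|\psi\|_{H^j(\Omega')}\leq C_j\big(\|Z^j\psi\|_{L^2(\Omega)}+\|\mc P\psi\|_{H^{j-2}(\Omega)}+\|\psi\|_{H^{j-1}(\Omega)}\big). \]
Its constant does not depend on $L$, by translation invariance in $\tau$. By the equation, the squares of the last two terms are of type $\mc E$. So there is $\tau_1\in(L-3,L-2)$ with
\[ \sum_{|\alpha|\leq j}\|\partial^\alpha\psi(\tau_1,\cdot)\|^2_{L^2(\B_3)}\leq C_je^{-2L}\|\mb f\|_j^2+\mc E. \]
Let $t_1=-e^{-\tau_1}$. The region $\{t_1\leq t\leq-\lambda,\ |x|\leq|t_1|+2|t|\}\subset\mc D$ has base $\{t_1\}\times\overline{\B_{3|t_1|}}$ and contains $\{-\lambda\}\times\B_{4\lambda}$. After rescaling by $|t_1|$ it lies in a fixed compact subset of $\mc M$. The ordinary energy estimate on this region therefore has a constant independent of $L$, if $\epsilon$ is small. Thus
\[ \|\mb Tv\|_j^2\leq C_je^{-2L}\|\mb f\|_j^2+\mc E. \]
We choose $L$ large, then $\epsilon$ small, and apply Young's inequality.
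\end{proof}

\subsection{Spectral decomposition}
Fix $k\geq j_0+2$, and fix $L$ so that Proposition \ref{prop:top} holds for $j\in\{k-2,k-1,k\}$. From now on constants may depend on $k$ and $L$. Let $\mb M\mb f:=\mb Tv$, where $v$ solves Eq.~\eqref{eq:lin} with $v[-1]=\mb f$. By Lemma \ref{lem:energy}, $\mb M$ extends to a bounded operator on each of these spaces $\mc H^j$.

\begin{lemma}
\label{lem:spec}
There exist $\theta\in(\frac12,1)$ and a finite-rank projection $\mb P$ on $\mc H^{k-2}$, commuting with $\mb M$, such that $\rg\mb P\subset\mc H^k$ and the following holds. The spectrum of $\mb M_u:=\mb M|_{\rg\mb P}$ lies in $\{|z|>\theta\}$, and the spectral radius of $\mb M(\mb I-\mb P)$ on $\mc H^{k-2}$ is less than $\theta$.
\end{lemma}

\begin{proof}
Let $j\in\{k-2,k\}$. The embedding $\mc H^j\hookrightarrow\mc H^{j-1}$ is compact. So for every $\delta_1>0$ there is a finite-rank orthogonal projection $\mb Q$ on $\mc H^j$ with $\|(\mb I-\mb Q)\mb f\|_{j-1}\leq\delta_1\|\mb f\|_j$. For small $\delta_1$, Proposition \ref{prop:top} gives $\|\mb M(\mb I-\mb Q)\|\leq\frac14$. Thus $\mb M$ is a finite-rank perturbation of an operator of norm at most $\frac14$. By the analytic Fredholm theorem, the spectrum of its complexification in $|z|>\frac14$ consists of isolated eigenvalues of finite algebraic multiplicity.

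Choose $\theta\in(\frac12,1)$ such that the circle $|z|=\theta$ misses the spectrum on both spaces, and set
\[ \mb P:=\mb I-\frac1{2\pi\mathrm i}\int_{|z|=\theta}(z-\mb M)^{-1}dz. \]
This projection is real and has the stated spectral properties. The two resolvents agree on $\mc H^k$, so $\mb P\mc H^k\subset\mc H^k$. Since $\mb P\mc H^k$ is dense in the finite-dimensional space $\rg\mb P$, it equals $\rg\mb P$.
\end{proof}

\section{The nonlinear theory}

\subsection{Estimates for the rescaling map}
If $u$ and $\tilde u$ solve Eq.~\eqref{eq:main}, then $v=u-\tilde u$ solves Eq.~\eqref{eq:pert} with $E=0$, $\tilde g^{\mu\nu}=g^{\mu\nu}(\partial u)$, and
\begin{equation}
\label{eq:Btilde}
\tilde B^\alpha\partial_\alpha v=\int_0^1\frac{\partial g^{\mu\nu}}{\partial V_\alpha}(\partial\tilde u+\sigma\partial v)\,d\sigma\cdot\partial_\alpha v\;\partial_\mu\partial_\nu\tilde u .
\end{equation}
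Suppose that $\tn{u-u_*}_k$ and $\tn{\tilde u-u_*}_k$ are $O(\epsilon)$. Then Eq.~\eqref{eq:close} holds, up to a constant, with $j=k-1$. If $\tilde u=u_*$, it holds with $j=k$.

Local existence, finite speed of propagation, Lemma \ref{lem:energy} and a continuity argument now give the usual Cauchy stability. If $\|\mb f\|_k$ is small, there is a unique solution $u$ on $\mc D$ with $u[-1]=u_*[-1]+\mb f$. It is smooth if $\mb f$ is, and
\begin{equation}
\label{eq:cauchy}
\tn{u-u_*}_k\lesssim\|\mb f\|_k .
\end{equation}
We define
\[ \mb R(\mb f):=\mb T(u-u_*),\qquad\mb N(\mb f):=\mb R(\mb f)-\mb M\mb f . \]

\begin{lemma}
\label{lem:R}
For small $\epsilon>0$ and $\|\mb f\|_k,\|\mb g\|_k\leq\epsilon$ we have
\begin{align}
\label{eq:Ra}
\|\mb R(\mb f)\|_k&\leq\tfrac14\|\mb f\|_k+C\|\mb f\|_{k-2},\\
\label{eq:Rb}
\|\mb R(\mb f)-\mb R(\mb g)\|_{k-1}&\leq\tfrac14\|\mb f-\mb g\|_{k-1}+C\|\mb f-\mb g\|_{k-2},\\
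\label{eq:Rc}
\|\mb N(\mb f)-\mb N(\mb g)\|_{k-2}&\leq C\epsilon\|\mb f-\mb g\|_{k-1}.
\end{align}
\end{lemma}

\begin{proof}
Assume first that $\mb f$ and $\mb g$ are smooth, with solutions $u$ and $\tilde u$. Eq.~\eqref{eq:Ra} follows from Proposition \ref{prop:top} for $u-u_*$ with $j=k$, combined with the interpolation inequality $\|\mb f\|_{k-1}\leq\delta_1\|\mb f\|_k+C(\delta_1)\|\mb f\|_{k-2}$. Eq.~\eqref{eq:Rb} is Proposition \ref{prop:top} for $v=u-\tilde u$ with $j=k-1$.

Let $v_0$ solve Eq.~\eqref{eq:lin} with the same data as $v$. Then $v-v_0$ has zero data and solves Eq.~\eqref{eq:lin} with the source
\[ E=(g^{\mu\nu}-\tilde g^{\mu\nu})\partial_\mu\partial_\nu v+(B^\mu-\tilde B^\mu)\partial_\mu v. \]
We have $\tn E_{k-3}\lesssim\epsilon\tn v_{k-1}\lesssim\epsilon\|\mb f-\mb g\|_{k-1}$. Lemma \ref{lem:energy} with $j=k-2$ gives Eq.~\eqref{eq:Rc}. General data are handled by approximation in $\mc H^k$, using weak lower semicontinuity of the norm for Eq.~\eqref{eq:Ra}.
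\end{proof}

\subsection{Removal of the unstable directions}
Smooth functions are dense in $\mc H^{k-2}$, and $\mb P$ has finite rank. So there is a linear map $\mb E:\rg\mb P\to C^\infty(\overline{\B_4},\R^5)^2$ with $\mb P\mb E=\mb I$. Let $\mb e_1,\dots,\mb e_N$ be a basis of its range. We extend these functions to elements of $C_c^\infty(\R^4,\R^5)^2$.

\begin{proposition}
\label{prop:LP}
There is a Lipschitz map $a$ from a small ball in $\mc H^k$ to $\R^N$, with $a(\mb 0)=0$, such that the iterates
\[ \mb f_0=\mb f+\sum_{i=1}^Na_i(\mb f)\mb e_i,\qquad\mb f_{l+1}=\mb R(\mb f_l) \]
are defined for all $l\geq0$ and satisfy $\|\mb f_l\|_k\lesssim\theta^l\|\mb f\|_k$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:spec} there are $\theta_1\in[\frac12,\theta)$ and an equivalent norm $|\cdot|$ on $\mc H^{k-2}$ with $|\mb M(\mb I-\mb P)\mb g|\leq\theta_1|\mb g|$. For a constant $A$ to be chosen, and for sequences $\mb F=(\mb f_l)_{l\geq0}$, put
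\[ [\mb g]_j:=\|\mb g\|_j+A|\mb g|,\qquad[\mb F]_j:=\sup_l\theta^{-l}[\mb f_l]_j . \]
The set $\mc X_\epsilon=\{[\mb F]_k\leq\epsilon\}$ is complete with respect to $[\,\cdot\,]_{k-1}$, because closed balls of $\mc H^k$ are weakly compact. On this set we define
\[ \mb h_l:=-\sum_{i\geq l}\mb M_u^{l-i-1}\mb P\mb N(\mb f_i) \]
and a new sequence $\mb K=\mb K(\mb F,\mb f)$ by
\[ \mb K_0:=\mb f+\mb E(\mb h_0-\mb P\mb f),\qquad\mb K_{l+1}:=(\mb I-\mb P)\mb R(\mb f_l)+\mb h_{l+1}. \]
Then $\mb P\mb K_l=\mb h_l$ and $\mb h_{l+1}=\mb M\mb h_l+\mb P\mb N(\mb f_l)$. Hence a fixed point satisfies $\mb P\mb f_{l+1}=\mb P\mb R(\mb f_l)$, and so $\mb f_{l+1}=\mb R(\mb f_l)$.

Let $\Delta$ denote the difference between the quantities belonging to two pairs $(\mb F,\mb f)$ and $(\mb G,\mb g)$. We treat two cases at once: either $j=k-1$, or $j=k$ and $(\mb G,\mb g)=(\mb 0,\mb 0)$. The spectral radius of $\mb M_u^{-1}$ is less than $\theta^{-1}$, so Eq.~\eqref{eq:Rc} gives
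\[ \|\Delta\mb h_l\|_k\leq C\epsilon\theta^l[\Delta\mb F]_j. \]
Since $\mb P:\mc H^{k-2}\to\mc H^k$ is bounded, Lemma \ref{lem:R} yields
\begin{align*}
|\Delta\mb K_{l+1}|&\leq\theta_1|\Delta\mb f_l|+C\epsilon\theta^l[\Delta\mb F]_j,\\
\|\Delta\mb K_{l+1}\|_j&\leq\tfrac14\|\Delta\mb f_l\|_j+C|\Delta\mb f_l|+C\epsilon\theta^l[\Delta\mb F]_j,\\
\|\Delta\mb K_0\|_j&\leq C\|\Delta\mb f\|_j+C\epsilon[\Delta\mb F]_j,
\end{align*}
with $C$ independent of $A$ and $\epsilon$. Fix $\theta_2\in(\theta_1,\theta)$, and then $A$ with $C+A\theta_1\leq A\theta_2$. We obtain
\[ [\Delta\mb K]_j\leq\Big(\frac{\theta_2}\theta+C'\epsilon\Big)[\Delta\mb F]_j+C'\|\Delta\mb f\|_j . \]
Fix $\epsilon$ so small that the bracket is less than $1$. The case $j=k$ shows that $\mb K(\cdot,\mb f)$ maps $\mc X_\epsilon$ to itself if $\|\mb f\|_k$ is small. The case $j=k-1$ shows that it is a contraction. By the same two estimates, the fixed point satisfies $[\mb F]_k\lesssim\|\mb f\|_k$ and is a Lipschitz function of $\mb f$ in $[\,\cdot\,]_{k-1}$. We define $a$ by $\sum a_i(\mb f)\mb e_i=\mb E(\mb h_0-\mb P\mb f)$.
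\end{proof}

\subsection{Localization}
It remains to cut off $u_*$ without creating an earlier singularity.

\begin{lemma}
\label{lem:cut}
There is a smooth solution $\bar u$ of Eq.~\eqref{eq:main} on $\mc M\cap\{t\geq-1\}$, with bounded support, such that $|\partial_t\bar u|\leq\frac34$ and $\bar u=u_*$ for $|x|\leq4$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R^4\setminus\{0\})$ satisfy $0\leq\chi\leq1$ and $\chi=1$ for $\frac12\leq|x|\leq1$. The data $\chi u_*[-\epsilon]$, $\epsilon\in[0,1]$, are bounded in every $\mc H^j(\R^4)$, and their second component is bounded by $\frac23$. For small $\epsilon$, the solution $\tilde u$ with these data at $t=-\epsilon$ therefore exists up to $t=0$ and satisfies $|\partial_t\tilde u|\leq\frac34$. By finite speed of propagation, it has bounded support and equals $u_*$ for $\frac58\leq|x|\leq\frac78$. Take $u_*$ for $|x|\leq\frac34$ and $\tilde u$ for $|x|\geq\frac34$, and rescale by the factor $1/\epsilon$.
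\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Set $\mb u_0:=\bar u[-1]$. For small $\mb f\in\mc H^k(\R^4)$, let $a(\mb f)$ and $(\mb f_l)$ be given by Proposition \ref{prop:LP}, applied to the restriction of $\mb f$ to $\B_4$.

The solution $\bar u$ is smooth and has bounded support on
\[ \mc D_0:=\Big\{-1\leq t\leq\min\big\{0,\tfrac{|x|-\lambda}2\big\}\Big\}\supset\mc D. \]
The argument for Eq.~\eqref{eq:cauchy} applies equally to $\bar u$ on $\mc D_0$. It shows that the solution $u$ with the stated data exists on $\mc D_0$, and that it is $O(\|\mb f\|_{\mc H^k(\R^4)})$-close to $\bar u$ in $H^k$ on each time slice, hence in $C^2$.

For $l\geq1$, let $u^{(l)}$ be the solution on $\mc D$ with data $u_*[-1]+\mb f_l$, and define
\[ u(t,x):=\lambda^lu^{(l)}(\lambda^{-l}t,\lambda^{-l}x)\qquad\text{on }\mc D_l:=\lambda^l\mc D. \]
Since $\lambda<\frac16$, only consecutive sets $\mc D_l$ intersect. On $\mc D_l\cap\mc D_{l+1}$ the two definitions have the same data at $t=-\lambda^{l+1}$, because $\mb f_{l+1}=\mb R(\mb f_l)$. This intersection is bounded above by a spacelike hypersurface, so they coincide there. The relative interiors of the $\mc D_l$, $l\geq0$, cover $\mc M\cap\{t\geq-1\}$. Thus $u$ is a solution on this set, and it is smooth if $\mb f$ is smooth.

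By Eq.~\eqref{eq:cauchy} and Proposition \ref{prop:LP},
\[ \tn{u^{(l)}-u_*}_k\lesssim\theta^l\|\mb f\|_{\mc H^k(\R^4)}. \]
Define $\omega>0$ by $\lambda^\omega=\theta$. For $t\in[-\lambda^l,-\lambda^{l+1}]$ the ball $\{t\}\times\B_{4|t|}$ lies in $\lambda^l\mc D$, and Eq.~\eqref{eq:conv} follows by scaling. Sobolev embedding gives
\[ |\partial(u-u_*)|+\lambda^l|\partial^2(u-u_*)|\lesssim\theta^l\|\mb f\|_{\mc H^k(\R^4)}\qquad\text{on }\mc D_l,\ l\geq1. \]
For small $\delta$ this proves the bounds on $\partial_tu$ and $\nabla u$. A time slice with $t\in[-\lambda^l,-\lambda^{l+1}]$ is covered by $\mc D_0,\dots,\mc D_l$, so $|\nabla^2u|\lesssim|t|^{-1}$. The matching lower bound follows from Eq.~\eqref{eq:conv} and $c_n>0$. \qed

\end{document}
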